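# The focusing Manakov system with step-like oscillating background: asymptotics along every ray

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing $N$-component nonlinear Schrödinger system with initial data equal to two arbitrary vector plane waves on the two half-lines. For $N\geq2$ the spectral curves involved are in general not hyperelliptic. For all values of the parameters and every $\xi=x/t$ we construct a curve with at most $N+1$ sheets and of genus at most $4N^3$. Outside a set of times of density zero, the solution along the ray $x=\xi t$ agrees up to $O(t^{-c})$ with a finite-gap solution attached to this curve. At all times, the curves give the mass between two rays up to $O(\ln^3t)$. Nothing is assumed about solitons, genericity, or the shape of level sets. The $g$-function comes from a harmonic map into a Euclidean building, and no local parametrices are used.

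## 1. Introduction

This paper treats the Riemann problem for the focusing vector nonlinear Schrödinger (NLS) equation, or Manakov system,
$$
iq_t+q_{xx}+2|q|^2q=0,\qquad q(x,0)=q^\pm(x,0)\ \text{ for }\pm x>0. \tag{1.1}
$$
Here $q=(q_1,\dots,q_N)$ is a row vector, and $q^\pm$ are the plane waves
$$
q_j^\pm(x,t)=A_j^\pm e^{i(b_j^\pm x-\omega_j^\pm t)},\qquad \omega^\pm_j=(b_j^\pm)^2-2|A^\pm|^2,
$$
with arbitrary $A^\pm\in\mathbb C^N$ and $b^\pm\in\mathbb R^N$. We describe the solution for large $t$ along each ray $\xi=x/t$.

### 1.1. The scalar equation

For $N=1$ the problem has been studied with the steepest descent method of Deift and Zhou [DZ] and the $g$-function mechanism [DVZ]. Buckingham and Venakides [BV] considered a symmetric shock. One vanishing background is treated in [BKS], equal backgrounds in [BM], and the modulation theory in [Bi].

Boutet de Monvel, Lenells, and Shepelsky [BLS1] found that general backgrounds lead to several scenarios, with sectors of genus $0$ to $3$. They carried out the analysis of a genus $3$ sector in [BLS2], which is our starting point, and of a transition zone in [BLS3].

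This approach proceeds sector by sector. One chooses the form of $g$, solves the equations for its branch points, determines the level set $\operatorname{Im}g=0$, and builds a parametrix at each critical point. In the main theorem of [BLS2], the existence of the sector and the absence of solitons are hypotheses.

### 1.2. The Manakov system

Much less is known for $N\geq2$. For parallel constant backgrounds, the inverse scattering transform was developed in [KBK], and solitonless long-time asymptotics were recently obtained by Zhang, Geng, Xue, and Jia [ZGXJ]. The leading term is then a scalar wave times a fixed vector. See [GZW] for the defocusing system.

When the components have different wave numbers, a single plane wave already has a curve with three or more sheets [FMMW]. Modulation equations have been derived in genus $0$ and $1$ [Wr, Ka, AB], and Adriazola and Biondini [AB] list a general Whitham theory for the system as an open problem. We know of no long-time asymptotic result for backgrounds of this kind.

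### 1.3. Summary of results

We construct a $g$-function for every $N$, every pair of plane waves, and every $\xi$ (Theorem 2.2). The main result, Theorem 2.3, shows that the solution is asymptotically finite-gap on the corresponding curve. Theorem 2.4 gives the distribution of mass. Rays that separate two sectors or carry solitons are included.

The proof has two main steps. First, the exponential growth rates of solutions of the Lax pair are obtained from a Dirichlet problem for maps into a building. Harmonic maps into buildings go back to Gromov and Schoen [GS], and their link with higher rank WKB problems is due to Katzarkov, Noll, Pandit, and Simpson [KNPS]. Here they take the place of the constructions available for two-sheeted curves [St, KR, Be].

Second, we deal with the critical points of $g$ without classifying them. We let the local data evolve in complex time while the global phases are frozen. The associated tau function, in the sense of [SW], has few zeros. At most times this forces an approximate Lax matrix of bounded degree.

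The results have limitations. They concern the pure step (1.1), and the estimates are not uniform in $\xi$. Theorem 2.3 omits a sparse set of times and does not compute the phases of the finite-gap solution.

### 1.4. Contents

Section 2 states the results. Section 3 sets up the Riemann–Hilbert (RH) problem and constructs the curve. Section 4 transforms the RH problem and proves the first estimates. Section 5 solves the model problem. The critical points are treated in Section 6, and Section 7 concludes the proof. The appendices contain the solution of the Cauchy problem and two elementary lemmas.

## 2. Main results

### 2.1. Notation

Let $n=N+1$ and $\Pi=\operatorname{diag}(1,0,\dots,0)$. Matrices are split into blocks of sizes $1$ and $N$. We write $\mathbb C^\pm$ for the open half-planes, $\hat{\mathbb C}$ for the sphere, $\hat{\mathbb R}=\mathbb R\cup\{\infty\}$, and $f^*(k)=f(\bar k)^\dagger$. Positive constants $C,c$ may depend on $\xi$ and on the data.

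The Lax pair is $T_x=UT$, $T_t=VT$, where
$$
U=-2ik\Pi+Q,\qquad V=-4ik^2\Pi+2kQ+i(2\Pi-I)(Q_x-Q^2),\qquad Q=\begin{pmatrix}0&q\\-q^\dagger&0\end{pmatrix}. \tag{2.1}
$$
We normalize $T(x,t,k)$ by $T(0,0,k)=I$ and put
$$
\Theta(x,t,k)=2kx+4k^2t=t\theta(k),\qquad \theta(k)=4k^2+2\xi k .
$$

For the plane waves, $T$ equals
$$
T^\pm=e^{-i\varphi_\pm}\exp\big(-ixL_\pm-it(L_\pm^2-2|A^\pm|^2)\big), \tag{2.2}
$$
where $\varphi_\pm=\operatorname{diag}(0,b^\pm x-\omega^\pm t)$ and $L_\pm(k)=2k\Pi-\operatorname{diag}(0,b^\pm)+iQ^\pm(0,0)$. Note that $L_\pm^*=L_\pm$. The nonconstant eigenvalues $\chi$ of $L_\pm$ form the rational curve
$$
\Gamma^\pm:\quad 2k=\chi-\sum_{j=1}^N\frac{|A_j^\pm|^2}{\chi+b_j^\pm},
$$
on which we mark the point $\chi=\infty$. As a cover of the $k$-sphere, each of these curves has at most $2N$ branch points, none in $\hat{\mathbb R}$. Let $\mathcal E$ be the set of branch points of both curves.

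**Proposition 2.1.** *Problem (1.1) has a unique solution that is smooth for $t>0$, continuous except at the origin, and on each strip $0\le t\le t_*$ is bounded and satisfies $q-q^\pm=O(1/|x|)$ as $x\to\pm\infty$.*

The proof is in Appendix A.

### 2.2. The spectral curve of a ray

**Theorem 2.2 (existence of the $g$-function).** *For each $\xi\in\mathbb R$ there are a connected compact Riemann surface $\Gamma_\xi$, covering the $k$-sphere with $n_\xi\le n$ sheets, a marked point $\infty_1$ over $\infty$, and a meromorphic differential $dG$ with the following properties.*

*(a) The cover is unramified over $\hat{\mathbb R}$. All periods of $dG$ are real. Its only pole is $\infty_1$, where*
$$
G=\theta(k)+G^{(1)}(\xi)k^{-1}+O(k^{-2}). \tag{2.3}
$$

*(b) The function $\lambda=dG/dk$ separates the sheets and is real over $\mathbb R$. Its finite poles lie over $\mathcal E$. The genus of $\Gamma_\xi$ is at most $4N^3$.*

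*(c) If $\pm\xi$ is large, then $\Gamma_\xi=\Gamma^\pm$. If the marked covers $\Gamma^+$ and $\Gamma^-$ differ, then the genus is positive on a nonempty open set of $\xi$.*

*(d) For all but finitely many $k$, the singular values of $T(\xi t,t,k)$ are $\exp(th_j(k)+O(\ln^3t))$. Here $h_1(k),\dots,h_n(k)$ are the values of $\operatorname{Im}G$ over $k$, completed by $n-n_\xi$ zeros.*

Property (d) determines $\Gamma_\xi$ and $dG$. They are obtained from the data by solving the Dirichlet problem of Proposition 3.2.

*Comment.* By (a), $dG=\xi\,dp+d\Omega$, where $dp$ and $d\Omega$ are the real-normalized quasimomentum and quasienergy. By (b), a branch point either belongs to the fixed set $\mathcal E$ or satisfies $\xi\,dp+d\Omega=0$. This is the self-similar form of the Whitham equations. For $N=1$, the differential $dG-\frac12d\theta$ plays the role of $dg$ in [BLS2].

### 2.3. Asymptotics along a ray

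Let $\lambda_1(k),\dots,\lambda_n(k)$ be the values of $\lambda$ over $k$, completed by zeros, and set
$$
P_\xi(k,\lambda)=\prod_{j=1}^n(\lambda-\lambda_j(k)).
$$
Given a finite set $Z\subset\hat{\mathbb C}$ and an integer $d$, let $\mathcal F_\xi$ be the set of rational $n\times n$ matrices $\mathcal B(k)$, with poles only in $Z$ and of order at most $d$, such that
$$
\mathcal B^*=\mathcal B,\qquad \det(\lambda-\mathcal B(k))=P_\xi(k,\lambda),\qquad \mathcal B=8k\Pi+O(1)\ \text{ as }k\to\infty. \tag{2.4}
$$
This is a compact real algebraic set. Each $\mathcal B\in\mathcal F_\xi$ generates a smooth solution $q_{\mathcal B}$ of the Manakov system on $\mathbb R^2$, along which the Lax equations $\mathcal B_x=[U,\mathcal B]$, $\mathcal B_t=[V,\mathcal B]$ keep $\mathcal B$ in $\mathcal F_\xi$. See Section 5.

The $q_{\mathcal B}$ are the *finite-gap solutions* with spectral polynomial $P_\xi$. For the integration of such Lax equations in theta functions, see [Kr, AHH]. Singular points of the curve $P_\xi=0$ are allowed, and they account for solitons and breathers.

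**Theorem 2.3 (asymptotics along every ray).** *Let $N\geq1$, $A^\pm\in\mathbb C^N$, $b^\pm\in\mathbb R^N$, and $\xi\in\mathbb R$. There are $Z$, $d$, $c>0$, and a set $\mathcal X\subset[1,\infty)$ with $\operatorname{meas}(\mathcal X\cap[1,t])=O(t^{1-c})$ such that the following holds. For each $t\geq1$ outside $\mathcal X$ there is $\mathcal B(t)\in\mathcal F_\xi$ with*
$$
q(\xi t+x',t+t')=q_{\mathcal B(t)}(x',t')+O(t^{-c}),\qquad t\to\infty, \tag{2.5}
$$
*uniformly for $(x',t')$ in compact sets.*

The next result has no exceptional times.

**Theorem 2.4 (distribution of mass).** *For every $\xi$ we have $q(\xi t,t)=O(\ln^3t)$ as $t\to\infty$. For all $\xi_1<\xi_2$,*
$$
\int_{\xi_1t}^{\xi_2t}|q(x,t)|^2dx=2t\big(G^{(1)}(\xi_2)-G^{(1)}(\xi_1)\big)+O(\ln^3t).
$$

We do not know whether the set $\mathcal X$ in Theorem 2.3 can be removed.

## 3. RH problem, harmonic map, and $g$-function

### 3.1. The basic RH problem

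Following [Zh, BiM], we enclose all finite spectral singularities in a circle. Fix a large radius $\rho_0$. For $|k|\ge\rho_0/4$, the eigenvalue $\chi_\pm=2k+|A^\pm|^2/(2k)+\cdots$ of $L_\pm$ is simple. Put
$$
\ell_\pm=\ker(L_\pm-\chi_\pm),\qquad H_\pm=\operatorname{im}(L_\pm-\chi_\pm).
$$
These spaces are holomorphic at $\infty$ and orthogonal for real $k$. Let $\binom{1}{\mu_\pm}$ span $\ell_\pm$, and set
$$
W_\pm=\begin{pmatrix}1&-\mu_\pm^*\\ \mu_\pm&I\end{pmatrix}\operatorname{diag}\big((1+\mu_\pm^*\mu_\pm)^{-1/2},(I+\mu_\pm\mu_\pm^*)^{-1/2}\big).
$$
Then $W_\pm^*W_\pm=I$, $\det W_\pm=1$, and $W_\pm(\infty)=I$. Block Gaussian elimination in $W_-^{-1}W_+$ gives
$$
W:=W_+\begin{pmatrix}1&0\\ r&I\end{pmatrix}=W_-\begin{pmatrix}1&\tilde r\\0&I\end{pmatrix}D. \tag{3.1}
$$
All factors are holomorphic at $\infty$, with $r,\tilde r=O(k^{-1})$ and $D=I+O(k^{-2})$ block diagonal. The first column of $W$ spans $\ell_-$, and the others span $H_+$.

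Let $\psi$ be smooth on $\mathbb R$, equal to $1$ for $k\le-\rho_0/2$ and to $0$ for $k\ge-\rho_0/4$. The positive matrix $(D^\dagger D)^{-\psi}$ has determinant $1$ and is of class $C^{1,1}$ on $\hat{\mathbb R}$. By spectral factorization [CG] it equals $\delta\delta^\dagger$, where $\delta$ is block diagonal, bounded and holomorphic in $\mathbb C^+$, with $\det\delta=1$ and $\delta=I+O(1/k)$.

For $|k|\geq\rho_0$ define
$$
\hat W=\begin{cases}W_+\delta,&0<\arg k<\pi/4,\\ W\delta,&\pi/4<\arg k<3\pi/4,\\ W_-D\delta,&3\pi/4<\arg k<\pi,\end{cases}
$$
and extend $\hat W$ to $\mathbb C^-$ by $\hat W^*\hat W=I$. It is unitary on the real axis, so it has no jump there.

**Basic RH problem.** For $t>0$, find an entire matrix $T(x,t,\cdot)$ such that
$$
\hat m:=T\hat We^{i\Theta\Pi}=I+O(1/k),\qquad k\to\infty .
$$

**Proposition 3.1.** *This problem has a unique solution, and $T^*T=I$, $\det T=e^{-i\Theta}$. Write $\hat m=I+\hat m_1/k+O(k^{-2})$. Then $T$ solves the Lax pair for a smooth solution $q$ of the Manakov system, and*
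$$
Q=2i[\Pi,\hat m_1],\qquad |q|^2=2i\,\partial_x(\hat m_1)_{11}. \tag{3.2}
$$

*Proof.* Take $T$ as the unknown inside the circle $|k|=\rho_0$ and $\hat m$ outside. This is an RH problem on the circle and four diagonal rays. By (3.1), the jumps on the rays are $I+O(e^{-ct|k|^2})$ for large $k$. The jumps are compatible at the nodes, and their determinant has no winding. So the problem is Fredholm of index zero [Zh].

If $T_0\hat We^{i\Theta\Pi}=O(1/k)$ with $T_0$ entire, then $T_0T_0^*$ is entire and tends to $0$. Hence $T_0=0$, which gives existence and uniqueness. Liouville's theorem gives the two identities. It also shows that $T_xT^{-1}$ and $T_tT^{-1}$ are the polynomial parts of $-2ik\hat m\Pi\hat m^{-1}$ and $-4ik^2\hat m\Pi\hat m^{-1}$. Expanding $\hat m_x=-2ik[\Pi,\hat m]+Q\hat m$ in powers of $1/k$ yields (2.1) and (3.2). ∎

Appendix A shows that this $q$ is the solution of (1.1) and that $T(0,0,k)=I$.

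### 3.2. Weights

Let $\mathcal K$ be the field generated over $\mathbb C(k)$ by all eigenvalues of $L_+$ and $L_-$. It is the function field of a Galois cover $\pi:\mathcal Y\to\hat{\mathbb C}$, ramified only over $\mathcal E$. The spaces $\ell_\pm$ and $H_\pm$ are defined over $\mathcal K$.

We want the exponential growth rate of $Tv$ for each $v\in\mathcal K^n$. Accordingly, a *weight* is a function on $\mathcal K^n\setminus\{0\}$ of the form
$$
h\Big(\sum_jc_jv_j\Big)=\max\{h_j:c_j\neq0\},
$$
where $v_1,\dots,v_n$ is a basis over $\mathcal K$ and $h_j\in\mathbb R$. Such a basis is *adapted* to $h$, and the multiset $\{h_j\}$ is the *type* of $h$. The subspaces $\{h\le w\}\cup\{0\}$ form the *flag* of $h$. The weights to which a fixed basis is adapted form an *apartment*.

Any two weights have a common adapted basis. The formula
$$
\operatorname{dist}(h,h')^2=\sum_j(h_j-h_j')^2
$$
makes the set $X$ of weights a complete CAT(0) space. It is a Euclidean building, the product of $\mathbb R$ with the cone over the Tits building of $\mathcal K^n$ [Co, KL]. We have $|h(v)-h'(v)|\le\operatorname{dist}(h,h')$.

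A map from a Riemann surface to $X$ is *harmonic* if it locally minimizes energy. A map into one apartment is harmonic exactly when its coordinates $h_j$ are. We use three known facts.

**(H1)** On a Lipschitz domain, each map of finite energy has the same trace as exactly one minimizer [KS, Theorem 2.2]. A harmonic map on a disk of radius $\rho$ is Lipschitz on the concentric disk of radius $\rho/2$, with constant at most $C\rho^{-1}\sup\operatorname{dist}(h,0)$. This follows from [KS, Theorem 2.4.6] and the Caccioppoli inequality.

**(H2)** The distance between two harmonic maps is subharmonic. See [BH, Lemma 3.2], or apply [GN, Theorem 4.18] in $X\times X$.

**(H3)** Outside a closed set of Hausdorff dimension zero, a harmonic map from a surface to a Euclidean building locally takes values in one apartment. This is [BDM, Theorem 1.1], which extends [GS] to buildings that are not locally finite.

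A *weight field* on an open set $\mathcal U\subset\mathbb C$ is a continuous Galois-equivariant map $h:\pi^{-1}(\mathcal U)\to X$. Equivariance means that $h_y(v)$ depends only on the germ of $v$ at $y$ as a function of $k$. We therefore write $h_k$.

### 3.3. The harmonic map

For $|k|\ge\rho_0$ and $\operatorname{Im}k\ge0$, let $h_k^0$ be the weight that is split by $\ell_-\oplus H_+$, with value $\operatorname{Im}\theta(k)$ on $\ell_-$ and $0$ on $H_+$. This field is harmonic.

**Proposition 3.2.** *There is a unique harmonic weight field $h=h^\xi$ on $\mathbb C^+$ that tends to $0$ on $\mathbb R$ and satisfies*
$$
\operatorname{dist}(h_k,h_k^0)=O(1/|k|),\qquad k\to\infty. \tag{3.3}
$$
*It obeys $\operatorname{dist}(h^\xi_k,h^{\xi'}_k)\le2|\xi-\xi'|\operatorname{Im}k$. It extends harmonically to $\mathbb C$ by the following rule: if the columns of $S$ are adapted to $h_k$ with values $h_j$, then the columns of $(S^*)^{-1}$ are adapted to $h_{\bar k}$ with values $-h_j$.*

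*Proof.* Uniqueness and the bound in $\xi$ follow from (H2) and the maximum principle.

For existence, let $h^{(\rho)}$ be the minimizer over the upper half-disk of radius $\rho$, with trace $0$ on the diameter and $h^0$ on the arc. It is equivariant by uniqueness, and bounded by (H2). Let $a_\rho$ be the supremum of $\operatorname{dist}(h^{(\rho)},h^0)$ over the semicircle $|k|=\rho_0$. Let $\omega$ be the harmonic measure of this semicircle in $\mathbb C^+\cap\{|k|>\rho_0\}$. Then $\operatorname{dist}(h^{(\rho)},h^0)\le a_\rho\omega$, and $\omega=O(1/|k|)$.

Fix $\rho_1$ with $\omega\le\frac12$ on $|k|=\rho_1$. Then $\operatorname{dist}(h^{(\rho)},0)\le a_\rho/2+C$ on $|k|=\rho_1$, hence also inside. Thus $a_\rho\le a_\rho/2+C'$, so $a_\rho$ is bounded. For $\rho'>\rho$, (H2) now gives $\operatorname{dist}(h^{(\rho)},h^{(\rho')})\le C/\rho$. The limit $h$ is harmonic by (H1) and (H2), and it satisfies (3.3).

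On bounded sets we have $\operatorname{dist}(h,0)\le C\operatorname{Im}k$. By (H1), $h$ is Lipschitz up to $\mathbb R$.

Near a real point, the reflection rule defines an isometric involution of $X$. The form $w^*v$ is anisotropic, so by Gram–Schmidt each weight has an orthogonal adapted basis. Hence $0$ is the only fixed point of the involution. On a small disk centered on $\mathbb R$, take the minimizer with the trace of the reflected map. It is symmetric by uniqueness, so it vanishes on the diameter. By (H2) it equals $h$ on the upper half-disk. ∎

### 3.4. The Riemann surface

*Proof of Theorem 2.2 (a)–(c).* Where $h$ lies locally in an apartment, write its coordinates as $h_j=\operatorname{Im}G_j$ with $G_j$ holomorphic, and put $\lambda_j=G_j'$. Up to order, the germs $h_j$ are determined by the type of $h$. So $P_\xi=\prod(\lambda-\lambda_j)$ is well defined, with holomorphic coefficients.

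By (H1) these coefficients are locally bounded off $\mathcal E$, so they extend across the exceptional set in (H3). Also by (H1), they have at most poles at $\mathcal E$ and at $\infty$. They are therefore rational.

A closed set of dimension zero does not disconnect a disk. Hence the identity between the type of $h$ and $\{\operatorname{Im}G_j\}$ persists under analytic continuation of the $G_j$. The germs $h_j$ thus form a single-valued function on a compact $n$-sheeted surface, possibly with several or repeated components. This function is harmonic over $\mathbb C$ and vanishes over $\mathbb R$.

In particular, $\lambda_i\equiv\lambda_j$ implies $h_i\equiv h_j$. Moreover, all $\lambda_j$ are real on $\mathbb R$. Their Puiseux series at points of $\hat{\mathbb R}$ therefore contain no fractional powers.

By (3.3), after relabeling, $h_1-\operatorname{Im}\theta$ and $h_2,\dots,h_n$ tend to zero in a sector at infinity. Consequently $G_1-\theta,G_2,\dots,G_n$ are holomorphic at $\infty$. Let $\Gamma_\xi$ be the component that contains $G_1$. On any other component the harmonic function is bounded, hence zero. This proves (a) and the first two assertions of (b).

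Since $dG$ is holomorphic at finite points, the poles of $\lambda$ over one point of $\mathcal E$ have total order at most $N$. So $\deg\lambda\le1+4N^2$. Riemann's inequality bounds the genus by $(n_\xi-1)(\deg\lambda-1)\le4N^3$.

For (c), let $\xi$ be large and positive. Give each eigenvector of $L_+$ with eigenvalue $\chi$ the value $\operatorname{Im}(\chi^2+\xi\chi)$. This defines a harmonic weight field. On the half-annulus $\rho_0<|k|<2\rho_0$ in $\mathbb C^+$, we have $\operatorname{Im}\chi_+\geq\operatorname{Im}k$, while $|\operatorname{Im}\chi|\le\frac12\operatorname{Im}k$ for the other eigenvalues. So $\ell_+$ carries the largest value there, and replacing $\ell_+$ by $\ell_-$ does not change the weight.

Make this replacement for all $|k|>\rho_0$. The resulting field is harmonic and satisfies (3.3). Hence it is $h^\xi$, and $\Gamma_\xi=\Gamma^+$. For large negative $\xi$, start from $L_-$ and project its eigenvectors in $H_-$ to $H_+$ along $\ell_-$.

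Finally, suppose $\Gamma_\xi$ has genus zero. Then $dG$ has exactly one zero, which by symmetry lies over $\hat{\mathbb R}$. So $\lambda$ has a pole at each ramification point, and $\Gamma_\xi$ is ramified only over $\mathcal E$. There are finitely many such marked covers of degree at most $n$. On each of them, (2.3) makes $G$ an affine function of $\xi$. By continuity of $h^\xi$, the set of $\xi$ at which a given one occurs is closed. If $\Gamma^+\neq\Gamma^-$, at least two of these disjoint closed sets are nonempty, so they cannot cover $\mathbb R$. ∎

## 4. Transformation of the RH problem

From now on $\xi$ is fixed, and $T(t)$ means $T(\xi t,t,k)$.

### 4.1. Charts

The distinct germs among $\lambda_1,\dots,\lambda_n$ are called *branches* and are indexed by $a$. A *chart* $(\mathcal U,S,G)$ consists of:

- a simply connected open set $\mathcal U$;
- a matrix $S$ over $\mathcal K$, holomorphic and invertible on $\mathcal U$;
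- a holomorphic matrix $G=\operatorname{diag}(G_j)$, with $G_i=G_j$ whenever $\lambda_i\equiv\lambda_j$.

We require that, for all $k\in\mathcal U$, the columns of $S$ be adapted to $h_k$ with values $\operatorname{Im}G_j(k)$. In a chart, $\Pi_a$ is the coordinate projection belonging to the branch $a$. Near a point $z\in\hat{\mathbb C}$ we use the coordinate $\zeta=k-z$, or $\zeta=1/k$ if $z=\infty$.

**Lemma 4.1.** *Let $z\in\hat{\mathbb C}$. Every point of a small punctured disk about $z$ lies in a chart. For every direction at $z$ there is a chart on an open sector with vertex $z$ around this direction.*

*Proof.* Call the zero sets of the differences $h_a-h_b$, $a\neq b$, *walls*. Each difference is the imaginary part of a nonconstant Puiseux series. So in a small punctured disk, the union of the walls consists of finitely many disjoint arcs from $z$, transversal to the circles $|\zeta|=\text{const}$.

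Off the walls, the flag of $h$ is locally constant by continuity. At a point of a wall, choose a basis adapted to the flags on both sides. Then $h$ lies locally in one apartment, and its coordinates are the harmonic functions $h_j$. Only finitely many bases are needed. After shrinking the disk they are holomorphic and invertible. This proves the first assertion.

Now take a sector so narrow and short that it contains only walls tangent to the given direction. By the leading terms of the Puiseux series, we may also assume that each $h_a-h_b$ vanishes at most once on a circular arc $\mathcal I$ across the sector.

For $\mathcal I'\subset\mathcal I$, call a basis *good on* $\mathcal I'$ if it is adapted there with values $h_1,\dots,h_n$, in this order. Let $\mathfrak a(\mathcal I')$ be the algebra of matrices $c$ over $\mathcal K$ with $c_{ij}=0$ unless $h_i\le h_j$ throughout $\mathcal I'$. Its invertible elements are exactly the changes of good basis.

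Suppose $S_1$ and $S_2$ are good on adjacent closed arcs $\mathcal I_1$ and $\mathcal I_2$, whose common endpoint $k_0$ is off the walls. Since each difference vanishes at most once,
$$
\mathfrak a(\{k_0\})=\mathfrak a(\mathcal I_1)+\mathfrak a(\mathcal I_2).
$$
The left side is a block triangular algebra, and both summands contain its block diagonal. Eliminating one block superdiagonal at a time, we factor $S_1^{-1}S_2=c_1c_2$ with $c_i\in\mathfrak a(\mathcal I_i)$. Then $S_1c_1=S_2c_2^{-1}$ is good on $\mathcal I_1\cup\mathcal I_2$.

After finitely many steps we have a basis that is good on $\mathcal I$. Each region between walls in the sector meets $\mathcal I$, so this basis is adapted on the whole sector. Shortening the sector gives a chart. ∎

Cover the sphere by finitely many of these disks. Let $Z$ be a finite set, symmetric under conjugation, that contains their centers, $\mathcal E$, $\infty$, and all points where two branches meet. Write $|\zeta|$ for the minimum over $z\in Z$ of the moduli of the local coordinates.

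For a small $\eta>0$ we get a finite atlas $(\mathcal U_\alpha,S_\alpha,G_\alpha)$ of $\hat{\mathbb C}\setminus Z$. It consists of sectors of radius $4\eta$ at the points of $Z$, and of disks lying in $\{|\zeta|>2\eta\}$. Each chart extends to a slightly larger sector or disk. Together with each chart we include its reflection $(\bar{\mathcal U},(S^*)^{-1},G^*)$, where $\bar{\mathcal U}$ is the conjugate set. We have $S_\alpha^{\pm1}=O(|\zeta|^{-C})$.

If $(S_\alpha^{-1}S_\beta)_{ij}\not\equiv0$ on a component of an overlap, then $\operatorname{Im}(G_{\beta j}-G_{\alpha i})\geq0$ there. By Harnack's inequality on the larger charts,
$$
\text{either}\quad\operatorname{Im}(G_{\beta j}-G_{\alpha i})\equiv0\quad\text{or}\quad\operatorname{Im}(G_{\beta j}-G_{\alpha i})\geq c|\zeta|^C. \tag{4.1}
$$
For each branch, $\kappa_a=G_{\beta a}-G_{\alpha a}$ is a real constant.

On a sector at a finite point $z$, we normalize $\operatorname{Re}G_\alpha(z)=0$ and put $g_\alpha=G_\alpha-G_\alpha(z)$. At infinity we label so that $G_1\sim\theta$, normalize $\hat G_\alpha:=G_\alpha-\theta\Pi$ to vanish at $\infty$, and put
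$$
g_\alpha=\hat G_\alpha+c_*\Pi/k .
$$
The real constant $c_*$ is chosen so that distinct branches have distinct $g_a$. Then $\kappa_a=0$ for two sectors with the same vertex, and $g_a=O(|\zeta|^{1/n})$. We take $\eta$ so small that the numbers $e^{-ig_a}$ are distinct for $0<|\zeta|\le4\eta$.

We also need the flag near infinity. Let $v_j$ be the columns of $S_\alpha$. By (3.3), $v_2,\dots,v_n$ span $H_+$ if the sector meets the first quadrant, and $v_1$ spans $\ell_-$ if it meets the second. By reflection, $v_2,\dots,v_n$ span $H_-$ in the third quadrant, and $v_1$ spans $\ell_+$ in the fourth.

The columns of $\hat W$ have the same properties. So $\hat W^{-1}S_\alpha$ is block diagonal on narrow sectors around the axes. The other sectors may be taken strictly inside the quadrants, and there it is block triangular. In all cases, if $\hat S_\alpha$ denotes its block diagonal part,
$$
e^{-it\theta\Pi}\,\hat W^{-1}S_\alpha\,e^{it\theta\Pi}=\hat S_\alpha+O(|k|^Ce^{-ct|k|^2}). \tag{4.2}
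$$

### 4.2. The transformed solution

Define
$$
M_\alpha(t)=T(t)S_\alpha e^{itG_\alpha}.
$$
On the reflected chart this matrix is $(M_\alpha^*)^{-1}$. By Liouville's theorem $\sum_jh_j=\operatorname{Im}\theta$, so $|\det M_\alpha|=|\det S_\alpha|$.

**Proposition 4.2.** *For large $t$,*
$$
\|M_\alpha^{\pm1}\|\le e^{C\ln^3t},\qquad|\zeta|\geq t^{-n}. \tag{4.3}
$$
*If $\eta$ is small enough, the following also holds for $|k|\ge1/(4\eta)$. We have $\|\hat m^{\pm1}\|\le e^t$, the matrices $\hat m^{\pm1}$ differ by $O(e^{-9t}/|k|)$ from matrices that are holomorphic there and at $\infty$, and*
$$
M_\alpha^{\pm1}=\big(\hat m\hat S_\alpha e^{it\hat G_\alpha}\big)^{\pm1}+O(e^{-9t}). \tag{4.4}
$$

*Proof.* The functions $u_\alpha=\ln\|M_\alpha\|$ are subharmonic. By (4.1) they differ by $O(\ln t)$ on overlaps, as long as $|\zeta|\geq t^{-n}/8$. They are $O(\ln t)$ on the corresponding part of $\mathbb R$, where $T$ is unitary. We need a comparable function at each point of $Z$.

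Let $z\in Z$ be finite. By equivariance, the flag of $h_z$ is invariant under the local monodromy. It therefore consists of subspaces that are single-valued and meromorphic near $z$. Such a flag has an adapted basis $S_z$ that is holomorphic and invertible at $z$.

On a sector at $z$ put $\mathsf w=\operatorname{Im}G_\alpha(z)$, order the columns of $S_z$ accordingly, and set $c=S_\alpha^{-1}S_z$. Then $c_{ij}=0$ unless $\mathsf w_i\le\mathsf w_j$, and
$$
T(t)S_ze^{-t\mathsf w}=M_\alpha(t)\,e^{-itg_\alpha}\,\big(e^{t\mathsf w}c\,e^{-t\mathsf w}\big). \tag{4.5}
$$
So the subharmonic function $u_z=\ln\|TS_ze^{-t\mathsf w}\|$ differs from $u_\alpha$ by $O(\ln t)$ where $|\zeta|\asymp t^{-n}$.

At infinity take $u_\infty=\ln\|m\|$, where $m=TWe^{it\theta\Pi}$. For fixed $t$ it is bounded near $\infty$ in $\mathbb C^+$, and it is $O(1)$ on $\mathbb R$ uniformly in $t$. By (3.3),
$$
\|(m^{-1}M_\alpha)^{\pm1}\|\le|k|^Ce^{Ct/|k|}. \tag{4.6}
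$$
So $u_\infty-u_\alpha=O(\ln t)$ where $|k|\asymp t^n$.

Map $\mathbb C^+$ to the unit disk. Cover its closure by disks of radius comparable to $t^{-n}$ about the points of $Z$, and by $O(\ln t)$ further disks. We take each of the latter inside a chart, with radius proportional to its distance from $Z$. Lemma B.1 then bounds all these functions by $C\ln^3t$. The determinant and the reflection give (4.3).

Next, (4.6) and the bound on $u_\infty$ give $\|\hat m^{\pm1}\|\le\exp(C\ln^3t+Ct/|k|)$. This is at most $e^t$ for $|k|\geq1/(5\eta)$ if $\eta$ is small and $t$ is large. The jumps of $\hat m^{\pm1}$ on the rays are then $O(e^{t-ct|k|^2})$, and they are analytic with the same bound near the rays. Subtracting their Cauchy integrals gives the holomorphic approximations. Finally, (4.4) follows from (4.2). ∎

Since $T=M_\alpha e^{-itG_\alpha}S_\alpha^{-1}$, estimate (4.3) proves Theorem 2.2 (d).

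### 4.3. Proof of Theorem 2.4

Let $f$ be the first column of $\hat me^{it(G_1-\theta)}$. It has norm $1$ for real $k$. Up to an error $O(e^{-t}|\zeta|)$, it is holomorphic in the disk $|\zeta|\le3\eta$ about $\infty$. By (4.3) and (4.4), it is bounded by $e^{C\ln^3t}$ on the boundary of this disk.

The two-constants theorem gives $\|f\|\le C$ for $|\zeta|\le\ln^{-3}t$. By Cauchy's estimate, the coefficient of $1/k$ in $f$ is $O(\ln^3t)$. That is,
$$
(\hat m_1)_{11}+itG^{(1)}(\xi)=O(\ln^3t),\qquad(\hat m_1)_{21}=O(\ln^3t).
$$
The theorem follows from (3.2). ∎

## 5. Solution of the model problem

Let $Z$ be as above and let $d\geq1$. Let $\mathcal F_\xi'$ be defined like $\mathcal F_\xi$, but without the last condition in (2.4). Its elements satisfy $\|\mathcal B\|=\max_j|\lambda_j|$ on $\mathbb R$. So $\mathcal F'_\xi$ is a compact algebraic subset of a finite-dimensional real vector space.

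For $|k|>1/(4\eta)$, the eigenprojection of $\mathcal B\in\mathcal F'_\xi$ for the simple eigenvalue $\lambda_1\sim8k$ is
$$
\mathcal P=\prod_{j\geq2}\frac{\mathcal B-\lambda_j}{\lambda_1-\lambda_j}. \tag{5.1}
$$
It is meromorphic at $\infty$ and orthogonal for real $k$, hence holomorphic at $\infty$. Moreover $\mathcal B=8k\mathcal P(\infty)+O(1)$. So $\mathcal B\in\mathcal F_\xi$ if and only if $\mathcal P(\infty)=\Pi$.

**Model problem.** Given $\mathcal B\in\mathcal F_\xi$ and $(x,t)\in\mathbb R^2$, find an entire matrix $T^{\rm mod}$ such that $E^{\rm mod}:=T^{\rm mod}e^{i\Theta\mathcal P}$ is holomorphic at $\infty$ and equals $I$ there.

This is an RH problem on the circle $|k|=1/(3\eta)$. It is uniquely solvable by the argument of Proposition 3.1. The solution depends continuously on $\mathcal B$ and smoothly on $(x,t)$. The matrix
$$
\mathcal B(x,t)=T^{\rm mod}\mathcal B\,(T^{\rm mod})^{-1}=E^{\rm mod}\mathcal B\,(E^{\rm mod})^{-1}
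$$
belongs to $\mathcal F_\xi$. Define $Q_{\mathcal B}$, and with it $q_{\mathcal B}$, by the expansion of its eigenprojection:
$$
\mathcal P(x,t)=\Pi+\frac{iQ_{\mathcal B}(x,t)}{2k}+O(k^{-2}). \tag{5.2}
$$

By Liouville's theorem, the logarithmic derivatives of $T^{\rm mod}$ in $x$ and $t$ are the polynomial parts of $-2ik\mathcal P(x,t)$ and $-4ik^2\mathcal P(x,t)$. These are the matrices (2.1) for $Q_{\mathcal B}$. So $q_{\mathcal B}$ solves the Manakov system, and the Lax equations hold. If $E^{\rm mod}=I+E_1^{\rm mod}/k+\cdots$, then
$$
Q_{\mathcal B}(x,t)=Q_{\mathcal B}(0,0)+2i[\Pi,E_1^{\rm mod}]. \tag{5.3}
$$

## 6. Local analysis

Put
$$
\mathsf P_a(t)=M_\alpha(t)\Pi_aM_\alpha(t)^{-1},\qquad B(t)=\sum_a\lambda_a\mathsf P_a(t).
$$
The matrix $B(t)$ has characteristic polynomial $P_\xi$. We will show that for most $t$ it is bounded and close to a rational matrix of fixed degree.

### 6.1. Conventions

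Let $t_0$ be large, and set
$$
\sigma=t_0^{-\gamma},\qquad\Delta=\sigma^{-1/n},\qquad\epsilon=\Delta^{-1/8}.
$$
Here $\gamma\in(0,1)$ is so small that the gap in (4.1) exceeds $t_0^{-1/2}$ for $|\zeta|\geq\sigma/8$. A quantity is *moderate* if it is $O(\exp(\ln^Ct_0))$, and *negligible* if it is $O(\exp(-t_0^c))$. We write $\approx$ for equality up to a negligible error.

Suppose holomorphic functions $f_\alpha$ are given on the charts, over an open subset of $\{|\zeta|>\sigma/8\}$, and $f_\alpha\approx f_\beta$ on overlaps. Glue them by a partition of unity and subtract the Cauchy transform of the $\bar\partial$-derivative, which is negligible. This gives one holomorphic function $f\approx f_\alpha$. We call this *patching*. It is linear and preserves constants.

For a function $f$ on a circle about $z\in Z$, we let $f_z^-$ be the part of its Laurent series with negative powers of $\zeta$.

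**Lemma 6.1.** *Let $t,t'\in[t_0,2t_0]$.*

*(a) On overlaps within $|\zeta|\geq\sigma/8$,*
$$
M_\beta(t)\Pi_aM_\beta(t')^{-1}\approx e^{i(t-t')\kappa_a}M_\alpha(t)\Pi_aM_\alpha(t')^{-1}.
$$

*(b) For each $z\in Z$ there is a matrix $K_z(t,t')$, holomorphic in $|\zeta|\le4\sigma$, such that*
$$
M_\alpha(t)e^{-i(t-t')g_\alpha}M_\alpha(t')^{-1}\approx K_z(t,t'),\qquad\sigma/4\le|\zeta|\le4\sigma .
$$

*Proof.* (a) Let $c=S_\alpha^{-1}S_\beta$. By (4.1), $M_\beta(t)\approx M_\alpha(t)\sum_ae^{it\kappa_a}\Pi_ac\,\Pi_a$. Since $c$ is block triangular, the diagonal blocks of $c^{-1}$ are the inverses of those of $c$. Now use (4.3).

(b) For finite $z$ take $K_z=T(t)S_ze^{-(t-t')\mathsf w}S_z^{-1}T(t')^{-1}$. The last factor in (4.5) is independent of $t$ up to an error $O(e^{-ct})$, and $e^{\pm itg_\alpha}=e^{o(t)}$ on the annulus. This gives the claim.

For $z=\infty$, (4.4) shows that the left side is $\approx\hat m(t)e^{-i(t-t')c_*\Pi/k}\hat m(t')^{-1}$. Replace $\hat m^{\pm1}$ by the holomorphic approximations of Proposition 4.2. ∎

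### 6.2. The flow with frozen phases

Write $\mathsf P_a=\mathsf P_a(t_0)$. For complex $s$ with $|s|\le12\Delta$, let $F_s$ be obtained by patching $\sum_ae^{-isg_a}\mathsf P_a$ on the annuli $\sigma/4<|\zeta|<4\sigma$. There $sg_a=O(1)$. Hence $F_s^{\pm1}$ are moderate and holomorphic in $s$, and
$$
F_0=I,\qquad F_sF_{s'}\approx F_{s+s'},\qquad F_sF_s^*\approx I\ \text{ for real }s .
$$
Fix a real point $k_*$ with $|\zeta|>4\eta$.

**Lemma 6.2.** *There is a moderate holomorphic function $\tau(s)$, $|s|\le12\Delta$, with $\tau(0)=1$ and the following properties.*

*(a) If $\tau(s)\neq0$, there is a matrix $R_s$, holomorphic in $|\zeta|>\sigma/4$, such that $R_s(k_*)=I$ and $R_s^{\rm in}:=R_sF_s$ extends holomorphically to the disks $|\zeta|<4\sigma$.*

*(b) The matrices $\tau R_s$ on $|\zeta|\geq\sigma/2$ and $\tau R_s^{\rm in}$ on $|\zeta|\le2\sigma$ are moderate and holomorphic in $s$.*

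*(c) If $s$ is real and $1/\tau(s)$ is moderate, then $R_sR_s^*\approx I$ and $R_s^{\rm in}(R_s^{\rm in})^*\approx I$.*

*Proof.* Work in $L^2$ of the circles $|\zeta|=\sigma$, with normalized arc length. The operator
$$
\mathcal Cf=\sum_{z\in Z}\big(f_z^--f_z^-(k_*)\big)
$$
is a uniformly bounded projection. Its kernel consists of the functions that are holomorphic inside the circles. On its range define
$$
\mathcal H_s\phi=\mathcal C\Big(\big[(1-\mathcal C)(\phi F_s^{-1})\big]F_s\Big).
$$

Truncate the Laurent series of the last factor $F_s$ to the powers $\zeta^l$ with $l\ge-j$. This leaves an operator of rank $O(j)$, and the error is at most $2^{-j}$ times a moderate number. So the singular values of $\mathcal H_s$ satisfy $s_j\le\mathcal M2^{-cj}$ with $\mathcal M\geq2$ moderate. Thus $\prod(1+s_j)\le\exp(C\ln^2\mathcal M)$ is moderate.

This product bounds both $\tau(s):=\det(1-\mathcal H_s)$ and the norm of the holomorphic operator $\tau(s)(1-\mathcal H_s)^{-1}$ [GK, Theorem V.5.1]. Since $\mathcal H_0=0$, we have $\tau(0)=1$.

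Put $\phi=-(1-\mathcal H_s)^{-1}\mathcal CF_s$ and $R_s=I+\mathcal C(\phi F_s^{-1})$. Then
$$
\mathcal C(R_sF_s)=\mathcal CF_s+(1-\mathcal H_s)\phi=0 .
$$
This proves (a). Cauchy's formula and the maximum principle give (b).

For (c), the function $R_sR_s^*$ outside and the function $R_s^{\rm in}(R^{\rm in}_s)^*$ inside agree on the annuli up to a negligible error. By Cauchy's formula both are negligibly close to a constant. At $k_*$ the value is $I$. ∎

### 6.3. A Lax matrix of bounded degree

**Proposition 6.3.** *There is an integer $d$, independent of $t_0$, such that the following holds for all $s\in[0,\Delta]$ outside a set of measure $O(\Delta^{1/2})$. The number $1/\tau(s)$ is moderate, and on $|\zeta|\geq\eta$,*
$$
R_s\mathsf P_aR_s^{-1}=O(1),\qquad R_sB(t_0)R_s^{-1}=\mathcal R+O(\epsilon^{1/2}).
$$
*Here $\mathcal R$ is rational, with poles only in $Z$ and of order at most $d$.*

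*Proof.* Let $p=n^3$. For integers $0\le l\le p$ put
$$
\Phi_a(l)=R_{s+l}\mathsf P_aR_s^{-1},\qquad\Lambda(\rho)=\max_{a,l}\ \sup_{|\zeta|\geq\rho}\|\Phi_a(l)\|,
$$
where the supremum runs over all charts. Since $\Phi_a(0)$ is a nonzero projection, $\Lambda\geq1$.

*Step 1: choice of $s$.* By Cartan's minimum modulus theorem [Le, Lecture 11], $1/\tau$ is moderate on $|s|\le2\Delta$ outside disks of total radius $1$. After removing a set of $s$ of bounded measure, Lemma 6.2 (c) applies to $s,s+1,\dots,s+p$. In particular, $\Lambda(\eta/2)$ is moderate.

Replace $\tau R_s$ and $\tau$ by their Taylor polynomials in $s$ of degree $\nu=\lceil1/\epsilon\rceil$. At the points just listed, this changes $R_s$ negligibly. For fixed $k$, the entries of the quotient span a space of rational functions of $s$ of dimension at most $n^2$.

Apply Lemma C.1 to this space. It applies to all linear combinations at once, and so to the entries of $R_{s+l}\mathsf P_aR_s^{-1}$ as functions of $l$. Thus, outside a set of $s$ of measure $O(\epsilon^{-3})$ that depends on $k$,
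$$
\Phi_a(l)=(\text{a polynomial in $l$ of degree}<n^2)+O\big(\epsilon\Lambda(|\zeta|)\big),\qquad0\le l\le p. \tag{6.1}
$$
By Fubini's theorem, after removing a further set of $s$ of measure $O(\epsilon^{-4})=O(\Delta^{1/2})$, (6.1) holds on the annuli $\eta/2\le|\zeta|\le\eta$ outside a set of area $\epsilon$.

*Step 2: holomorphic combinations.* Near $z\in Z$ put $w_a=e^{-ig_a}$. Patching $\sum_aw_a^l\Phi_a(l)$ gives a holomorphic function on $\sigma/2<|\zeta|<4\eta$. On $|\zeta|=\sigma$ this function is
$$
\approx R_{s+l}F_lR_s^{-1}\approx R^{\rm in}_{s+l}(R_s^{\rm in})^{-1}.
$$
Its negative part is therefore negligible. So there is a matrix $N_z(l)$, holomorphic in the disk $|\zeta|<4\eta$, with
$$
N_z(l)\approx\sum_aw_a^l\Phi_a(l),\qquad2\sigma\le|\zeta|<4\eta. \tag{6.2}
$$

*Step 3: interpolation.* Fix $0\le j<n$ and $0\le l_0\le p$. Let $B_{j,l_0}$ be obtained by patching $\sum_a\lambda_a^j\Phi_a(l_0)$ on $|\zeta|>\eta/4$. This is possible by Lemma 6.1 (a).

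Near $z$, let $\sum_lc_lw^l$ be the Hermite interpolation polynomial that has the same Taylor polynomial of degree $n^2-1$ as $\lambda_a^j(w/w_a)^{l_0}$ at each $w_a$. Its degree is less than $p$. The coefficients $c_l$ are symmetric in the branches, so they are single-valued. They are holomorphic for $0<|\zeta|<4\eta$ and meromorphic at $z$. Let $d\geq1$ bound the orders of all their poles. This number does not depend on $t_0$.

For every polynomial $f$ of degree less than $n^2$,
$$
\sum_lc_lw_a^lf(l)=f(w\partial_w)\sum_lc_lw^l\Big|_{w=w_a}=\lambda_a^jf(l_0).
$$
Consider the holomorphic function $E_z=B_{j,l_0}-\sum_lc_lN_z(l)$ on $\eta/2\le|\zeta|\le\eta$. By (6.1) and (6.2), it is $O(\epsilon\Lambda(|\zeta|))$ outside a set of area $\epsilon$. It is $O(\Lambda(|\zeta|))$ everywhere.

*Step 4: the bound.* Since $\Lambda\geq1$ and $\Lambda(\eta/2)$ is moderate, there is $\rho\in[\eta/2+\epsilon^{1/4},\eta]$ with
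$$
\Lambda(\rho-\epsilon^{1/4})\le2\Lambda(\rho).
$$
Average Cauchy's formula over the radii between $\rho-\epsilon^{1/4}$ and $\rho-\frac12\epsilon^{1/4}$. This gives $(E_z)_z^-=O(\epsilon^{1/2}\Lambda(\rho))$ for $|\zeta|\geq\rho$. The matrix
$$
\mathcal R_{j,l_0}=B_{j,l_0}-\sum_{z\in Z}(E_z)_z^-
$$
is rational, with poles only in $Z$ and of order at most $d$.

On a real interval about $k_*$, the matrix $T$ is unitary and the $R_{s+l}$ are nearly unitary. So $B_{j,l_0}=O(1)$ there. All norms on our finite-dimensional space of rational matrices are equivalent. Hence $\mathcal R_{j,l_0}$ and $B_{j,l_0}$ are $O(1+\epsilon^{1/2}\Lambda(\rho))$ on all of $|\zeta|\geq\rho$.

The branches $\lambda_a$ are bounded and separated on that set. Inverting a Vandermonde matrix gives
$$
\Lambda(\rho)\le C\big(1+\epsilon^{1/2}\Lambda(\rho)\big).
$$
Thus $\Lambda(\rho)=O(1)$. Take $\mathcal R=\mathcal R_{1,0}$. ∎

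### 6.4. Restoring the phases

**Proposition 6.4.** *Let $s$ be as in Proposition 6.3, and let $t=t_0+s$. On $|\zeta|\geq2\eta$ we have $B(t)=O(1)$ and $B(t)=\mathcal R'+O(\epsilon^{1/2})$. Here $\mathcal R'$ is rational, with poles only in $Z$ and of order at most $d$.*

*Proof.* Put $Y_\alpha=M_\alpha(t)M_\alpha(t_0)^{-1}R_s^{-1}$. This matrix and its inverse are moderate on $|\zeta|\geq\sigma/2$. By Lemma 6.1 (a),
$$
Y_\beta\approx Y_\alpha\sum_ae^{is\kappa_a}R_s\mathsf P_aR_s^{-1}. \tag{6.3}
$$

For two sectors at the same $z$, the last sum is $I$. On $|\zeta|=\sigma$, Lemma 6.1 (b) gives $Y_\alpha\approx K_z(t,t_0)(R_s^{\rm in})^{-1}$. As in Step 2 above, there is a matrix $Y_z$, holomorphic in $|\zeta|<4\eta$, with $Y_z\approx Y_\alpha$ for $|\zeta|\geq2\sigma$. By reflection and the maximum principle, $Y_zY_{\bar z}^*\approx I$ on the whole disk.

The disks $|\zeta|<4\eta$ and the disk charts form a fixed finite cover of the sphere. On it consider the subharmonic functions $\ln\|Y_z\|$ and $\ln\|Y_\alpha\|$. By (6.3) and Proposition 6.3, they differ by $O(1)$ on overlaps. They are also $O(1)$ on $\hat{\mathbb R}$. For $Y_z$ this follows from the reflection identity. For $Y_\alpha$ it follows from
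$$
Y_\alpha=T(t)S_\alpha e^{isG_\alpha}S_\alpha^{-1}T(t_0)^{-1}R_s^{-1}.
$$
Apply Lemma B.1 to a fixed refinement of the cover, in each half-plane. It shows that all these matrices are $O(1)$. By reflection, so are their inverses.

Now $B(t)=Y_\alpha\big(R_sB(t_0)R_s^{-1}\big)Y_\alpha^{-1}$ is bounded on $|\zeta|\geq\eta$. On $\eta\le|\zeta|<4\eta$ it equals $Y_z\mathcal RY_z^{-1}+O(\epsilon^{1/2})$, and the first term has a pole of order at most $d$ at $z$. Patch $B(t)$ and subtract the negative parts of the errors. The result is $\mathcal R'$. ∎

## 7. Final steps

### 7.1. The approximate solution

Cut the time axis into consecutive windows $[t_0,t_0+\Delta(t_0)]$. Let $\mathcal X$ consist of a bounded initial interval and the times excluded in Proposition 6.3. Since $\Delta=t_0^{\gamma/n}$,
$$
\operatorname{meas}(\mathcal X\cap[1,t])=O\big(t^{1-\gamma/(2n)}\big).
$$

Let $t\notin\mathcal X$. We have $B(t)^*\approx B(t)$ and $\det(\lambda-B(t))=P_\xi$. So the bounded matrix $\mathcal R'$ of Proposition 6.4 satisfies the polynomial equations that define $\mathcal F_\xi'$ up to $O(t^{-c})$. In particular, $\mathcal F'_\xi$ is not empty. By the Łojasiewicz inequality there is $\mathcal B\in\mathcal F_\xi'$ such that, with a smaller $c$,
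$$
B(t)=\mathcal B+O(t^{-c}),\qquad|\zeta|\geq2\eta .
$$

By (5.1) and (4.4), it follows that
$$
\hat m\Pi\hat m^{-1}=\mathcal P+O(t^{-c}),\qquad|k|=1/(3\eta). \tag{7.1}
$$
Outside this circle the left side is holomorphic up to an exponentially small error. By (3.2), it has the expansion $\Pi+iQ(\xi t,t)/(2k)+\cdots$. So $\mathcal P(\infty)=\Pi+O(t^{-c})$.

After conjugating $\mathcal B$ by a constant unitary matrix $I+O(t^{-c})$, we may assume that $\mathcal B\in\mathcal F_\xi$. This is the matrix $\mathcal B(t)$ of Theorem 2.3. Comparison with (5.2) gives
$$
q(\xi t,t)=q_{\mathcal B}(0,0)+O(t^{-c}). \tag{7.2}
$$

### 7.2. Asymptotics of $q$

For $(x',t')$ in a compact set, define
$$
E=\begin{cases}T(\xi t+x',t+t')\,T(\xi t,t)^{-1},&|k|<1/(3\eta),\\ \hat m(\xi t+x',t+t')\,\hat m(\xi t,t)^{-1},&|k|>1/(3\eta).\end{cases}
$$
Across the circle, $E$ has the jump $\exp\big(i\Theta(x',t')\,\hat m\Pi\hat m^{-1}\big)$, with $\hat m$ taken at $(\xi t,t)$. By (7.1), this differs from the jump of the model problem by $O(t^{-c})$. On the four rays the jump of $E$ is $I+O(e^{2t-ct|k|^2})$. This is exponentially close to $I$ in $L^1\cap L^\infty$, because $\eta$ is small.

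Since $\mathcal F_\xi$ is compact, the model solution and its inverse are uniformly bounded. The quotient of $E$ by the model solution therefore solves a small-norm RH problem on a fixed contour. Writing $E=I+E_1/k+\cdots$, we obtain $E_1=E_1^{\rm mod}+O(t^{-c})$.

By (3.2),
$$
Q(\xi t+x',t+t')=Q(\xi t,t)+2i[\Pi,E_1].
$$
Together with (5.3) and (7.2), this gives (2.5). Theorem 2.3 is proved. ∎

## Appendix A. The Cauchy problem

We prove Proposition 2.1 and identify its solution with the one in Proposition 3.1.

Put $m=T$ for $|k|<\rho_0$. Outside this disk put $m=TWe^{i\Theta\Pi}$ in $\mathbb C^+$, and extend by $m^*m=I$. On the two real rays, the jump of $m$ is
$$
J=\begin{pmatrix}1+r^*r&r^*e^{-i\Theta}\\ re^{i\Theta}&I\end{pmatrix}.
$$
For $t>0$, Proposition 3.1 gives $m=I+O(1/k)$ and
$$
q=2i\lim_{k\to i\infty}k\,m_{12}. \tag{A.1}
$$

*Initial values.* Let $m^{(\pm)}=T^\pm W_\pm e^{i\Theta\Pi}$. By (2.2), these matrices are holomorphic at $\infty$, equal $I$ there, and give $q^\pm$ through (A.1). They and their inverses are bounded by $C\exp(C(|x|+t)/|k|)$.

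At $t=0$ take $T=T^\pm$ for $\pm x\geq0$. By (3.1), in $\mathbb C^+$ we then have
$$
m=m^{(+)}\begin{pmatrix}1&0\\ re^{2ikx}&I\end{pmatrix}\ \ (x\geq0),\qquad m=m^{(-)}\begin{pmatrix}1&\tilde re^{-2ikx}\\0&I\end{pmatrix}D\ \ (x\le0).
$$
So $m$ solves the RH problem at $t=0$ as well, and (A.1) returns the initial data for $x\neq0$.

*Continuity.* For every $t\geq0$ the RH problem has a solution that is bounded together with its inverse. Its singular integral operator is therefore invertible on $L^2$. The function $J-I$ is continuous in $(x,t)$ with values in $L^2\cap L^\infty$. Hence the boundary value $m_--I$ is continuous with values in $L^2$. Away from the origin,
$$
q=-\frac1\pi\int\big((m_--I)(J-I)\big)_{12}\,dk-\frac1\pi\int J_{12}\,dk, \tag{A.2}
$$
where the last integral is improper.

We have $r^*=\text{const}/(k+i)+O(k^{-2})$. So, up to continuous terms, (A.2) is a multiple of $\int_{\mathbb R}e^{-i\Theta}(k+i)^{-1}dk$. This is the free Schrödinger evolution of a one-sided exponential. It is bounded, and continuous off the origin.

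*Large $x$.* Let $t\le t_*$, let $x$ be large and positive, and enlarge the circle to the radius $\rho=x/(8t_*)$. Then $m^{(+)}$ and its inverse are bounded for $|k|\geq\rho/2$. Consider $T(T^+)^{-1}$ inside the circle and $m(m^{(+)})^{-1}$ outside.

On the circle, its jump is $I+O(x^{-1}e^{-x|\operatorname{Im}k|})$. On the real rays it is
$$
m^{(+)}J(m^{(+)})^{-1}=I+f_+e^{i\Theta}+f_-e^{-i\Theta}+O(k^{-2}),\qquad f_\pm=O(k^{-1}),\quad f_\pm'=O(k^{-2}).
$$
This is a small-norm problem, and the analogue of (A.2) gives $q-q^+$. The first integral is $O(1/x)$ by the Cauchy–Schwarz inequality.

In the second integral, only the oscillatory terms need attention. Let $k_0=-x/(4t)$. By van der Corput's lemma, the range $|k-k_0|\le|k_0|/2$ contributes $O(t^{-1/2}|k_0|^{-1})=O(1/x)$. Elsewhere $|\partial_k\Theta|\geq x$, and we integrate by parts. Thus $q-q^+=O(1/x)$.

For $x\to-\infty$, use the second factorization in (3.1). The factor $D$ can be dropped, since it does not affect (A.1).

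*Uniqueness.* The difference of two solutions in the stated class lies in $C([0,t_*];L^2)$. The nonlinearity is Lipschitz on bounded sets. Duhamel's formula and Gronwall's inequality show that the difference is zero. ∎

## Appendix B. Gluing subharmonic functions

The following is a quantitative form of Richberg's patching argument [Ri].

**Lemma B.1.** *Let $D_1,\dots,D_K$ be disks with centers in the closed unit disk $\overline{\mathbb D}$ and radii in $[\rho,1]$. Suppose the concentric disks of half the radii cover $\overline{\mathbb D}$. Let $u_i$ be subharmonic in $D_i\cap\mathbb D$. Suppose that, for some $\mu>0$, $|u_i-u_j|\le\mu$ on overlaps and $\limsup u_i\le\mu$ at each point of $D_i\cap\partial\mathbb D$. Then*
$$
u_i\le\mu+3K\mu\ln(4/\rho).
$$

*Proof.* Let $D_i$ have center $w_i$ and radius $\rho_i$, and put $\phi_i(w)=3\mu\ln^+(2|w-w_i|/\rho_i)$. This function is subharmonic. It vanishes on the smaller disk and exceeds $2\mu$ near $\partial D_i$. Set
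$$
u(w)=\max_{i:\,w\in D_i}\Big(u_i(w)+\sum_{j\neq i}\phi_j(w)\Big).
$$
Near $\partial D_i$ the $i$-th term is not the largest. So $u$ is subharmonic in $\mathbb D$. The maximum principle bounds it by $\mu+3K\mu\ln(4/\rho)$, and $u_i\le u$. ∎

## Appendix C. Spaces of rational functions

**Lemma C.1.** *Let $\mathcal V$ be a space of rational functions of dimension at most $n^2$. Suppose they have a common denominator, and that it and all numerators have degree at most $\nu$, where $\nu\geq1$. Let $p=n^3$, and let $\epsilon>0$ be small in terms of $n$. Then for real $s$ outside a set of measure $C\nu^2/\epsilon$, every $f\in\mathcal V$ admits a polynomial $f_0$ of degree less than $n^2$ with*
$$
\max_{l=0,\dots,p}|f(s+l)-f_0(l)|\le C\epsilon\max_{l=0,\dots,p}|f(s+l)| .
$$
*The constant depends only on $n$.*

*Proof.* Let $f_1,\dots,f_e$ be a basis. Let $\mathcal W_j$ be the Wronskian of $f_1,\dots,f_j$, with $\mathcal W_0=1$. These are nonzero rational functions, with $O(\nu)$ zeros and poles in all. By the Frobenius factorization, $\mathcal V$ is the kernel of
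$$
(\partial-\phi_e)\cdots(\partial-\phi_1),\qquad\phi_j=\big(\ln(\mathcal W_j/\mathcal W_{j-1})\big)' .
$$

Exclude all $s$ within distance $\nu/\epsilon$ of one of these zeros or poles. For the remaining $s$, each $\phi_j$ is $O(\epsilon)$ on the complex disk of radius $p+1$ about $s$. Hence, on $[s,s+p]$, every $f\in\mathcal V$ solves an equation
$$
f^{(e)}=\sum_{i<e}O(\epsilon)f^{(i)}.
$$

Let $f_0$ be the Taylor polynomial of $f(s+\cdot)$ of degree $e-1$. By Gronwall's inequality, $f(s+\cdot)-f_0=O(\epsilon\|f_0\|)$ on $[0,p]$, for any fixed norm on such polynomials. Choose the norm $\max_{l=0,\dots,p}|f_0(l)|$. For small $\epsilon$ it is at most $2\max_l|f(s+l)|$. ∎

## References

[AB] J. Adriazola and G. Biondini, *On the dispersionless limit of the Manakov system, its Riemann invariants, and the modulational stability of its counterpropagating plane waves*, arXiv:2609.26669.

[AHH] M. R. Adams, J. Harnad, and J. Hurtubise, *Isospectral Hamiltonian flows in finite and infinite dimensions II*, Comm. Math. Phys. 134 (1990).

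[BDM] C. Breiner, B. K. Dees, and C. Mese, *Harmonic maps into Euclidean buildings and non-Archimedean superrigidity*, arXiv:2408.02783.

[Be] M. Bertola, *Boutroux curves with external field: equilibrium measures without a variational problem*, Anal. Math. Phys. 1 (2011).

[BH] Y. Benoist and D. Hulin, *Bounded harmonic maps*, arXiv:2303.16673.

[Bi] G. Biondini, *Riemann problems and dispersive shocks in self-focusing media*, Phys. Rev. E 98 (2018).

[BiM] D. Bilman and P. D. Miller, *A robust inverse scattering transform for the focusing nonlinear Schrödinger equation*, Comm. Pure Appl. Math. 72 (2019).

[BKS] A. Boutet de Monvel, V. P. Kotlyarov, and D. Shepelsky, *Focusing NLS equation: long-time dynamics of step-like initial data*, Int. Math. Res. Not. (2011).

[BLS1] A. Boutet de Monvel, J. Lenells, and D. Shepelsky, *The focusing NLS equation with step-like oscillating background: scenarios of long-time asymptotics*, Comm. Math. Phys. 383 (2021).

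[BLS2] A. Boutet de Monvel, J. Lenells, and D. Shepelsky, *The focusing NLS equation with step-like oscillating background: the genus 3 sector*, Comm. Math. Phys. 390 (2022).

[BLS3] A. Boutet de Monvel, J. Lenells, and D. Shepelsky, *The focusing NLS equation with step-like oscillating background: asymptotics in a transition zone*, J. Differential Equations 429 (2025).

[BM] G. Biondini and D. Mantzavinos, *Long-time asymptotics for the focusing nonlinear Schrödinger equation with nonzero boundary conditions at infinity and asymptotic stage of modulational instability*, Comm. Pure Appl. Math. 70 (2017).

[BV] R. Buckingham and S. Venakides, *Long-time asymptotics of the nonlinear Schrödinger equation shock problem*, Comm. Pure Appl. Math. 60 (2007).

[CG] K. Clancey and I. Gohberg, *Factorization of Matrix Functions and Singular Integral Operators*, Birkhäuser, 1981.

[Co] C. Cornut, *Filtrations and buildings*, Mem. Amer. Math. Soc. 266 (2020).

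[DVZ] P. Deift, S. Venakides, and X. Zhou, *New results in small dispersion KdV by an extension of the steepest descent method for Riemann–Hilbert problems*, Int. Math. Res. Not. (1997).

[DZ] P. Deift and X. Zhou, *A steepest descent method for oscillatory Riemann–Hilbert problems*, Ann. of Math. 137 (1993).

[FMMW] M. G. Forest, D. W. McLaughlin, D. J. Muraki, and O. C. Wright, *Nonfocusing instabilities in coupled, integrable nonlinear Schrödinger pdes*, J. Nonlinear Sci. 10 (2000).

[GK] I. Gohberg and M. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, Amer. Math. Soc., 1969.

[GN] N. Gigli and F. Nobili, *A differential perspective on gradient flows on CAT(κ)-spaces and applications*, arXiv:2012.12952.

[GS] M. Gromov and R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[GZW] X. Geng, H. Zhang, and J. Wei, *Large-time asymptotics for the defocusing Manakov system on a nonzero background*, arXiv:2512.21841.

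[Ka] A. M. Kamchatnov, *On periodic solutions and their modulations for the Manakov system*, arXiv:1401.3828.

[KBK] D. Kraus, G. Biondini, and G. Kovačič, *The focusing Manakov system with nonzero boundary conditions*, Nonlinearity 28 (2015).

[KL] B. Kleiner and B. Leeb, *Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings*, Publ. Math. IHÉS 86 (1997).

[KNPS] L. Katzarkov, A. Noll, P. Pandit, and C. Simpson, *Harmonic maps to buildings and singular perturbation theory*, Comm. Math. Phys. 336 (2015).

[KR] S. Kamvissis and E. A. Rakhmanov, *Existence and regularity for an energy maximization problem in two dimensions*, J. Math. Phys. 46 (2005).

[Kr] I. M. Krichever, *Methods of algebraic geometry in the theory of non-linear equations*, Russian Math. Surveys 32 (1977).

[KS] N. Korevaar and R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).

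[Le] B. Ya. Levin, *Lectures on Entire Functions*, Amer. Math. Soc., 1996.

[Ri] R. Richberg, *Stetige streng pseudokonvexe Funktionen*, Math. Ann. 175 (1968).

[St] H. Stahl, *The convergence of Padé approximants to functions with branch points*, J. Approx. Theory 91 (1997).

[SW] G. Segal and G. Wilson, *Loop groups and equations of KdV type*, Publ. Math. IHÉS 61 (1985).

[Wr] O. C. Wright, *Modulational instability in a defocussing coupled nonlinear Schrödinger system*, Physica D 82 (1995).

[ZGXJ] H. Zhang, X. Geng, B. Xue, and M. Jia, *The focusing coupled nonlinear Schrödinger equation with parallel nonzero boundary conditions: long-time asymptotics*, arXiv:2610.37183.

[Zh] X. Zhou, *The Riemann–Hilbert problem and inverse scattering*, SIAM J. Math. Anal. 20 (1989); *Direct and inverse scattering transforms with arbitrary spectral singularities*, Comm. Pure Appl. Math. 42 (1989).
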